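\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Random attractors for SPDE with Lipschitz noise]{Random attractors for monotone stochastic partial differential equations with Lipschitz noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{stochastic flows, random attractors, nonlinear multiplicative noise, metric entropy, stochastic $p$-Laplace equation.}
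\subjclass[2020]{37L55, 60H15; 37L30, 35K92}

\begin{document}
\begin{abstract}
We show that monotone stochastic partial differential equations (SPDE) with an arbitrary Lipschitz, Hilbert--Schmidt diffusion coefficient generate a compact random dynamical system, provided the drift dissipates differences in a norm whose unit ball satisfies Dudley's entropy condition. Dissipative equations of this type have a random attractor of finite fractal dimension. The entropy condition is sharp on the logarithmic scale. For the drift $-(-\Delta)^s$ in dimension $d$, a flow exists for all Lipschitz coefficients if and only if $d<2s$. For the degenerate $p$-Laplacian it can fail in every dimension. For additive and scalar linear noise we obtain Gess's theorem on random attractors without its auxiliary strongly monotone operator and with the optimal constant.
\end{abstract}
\maketitle

\section{Introduction}

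We are concerned with the pathwise dynamics of
\begin{equation}\label{eq:spde}
 dX_t=A(X_t)\,dt+B(X_t)\,dW_t
\end{equation}
in a Gelfand triple $V\subseteq H\subseteq V^*$, where $A$ is monotone and coercive and $B$ is Lipschitz on $H$. Gess \cite[Theorems 3.5, 3.6]{G13} constructed a stochastic flow and a random attractor when $V\subseteq H$ is compact and the noise is affine, that is, the sum of a trace-class Wiener process and $\mu X\circ d\beta$ with a real Brownian motion $\beta$. He also assumed that the triple carries a strongly monotone operator (condition (V)). The variational theory solves \eqref{eq:spde} for every Lipschitz $B$, so it is natural to ask whether his theorem holds for every such $B$.

The first obstacle is the flow itself. Solutions are defined up to null sets that depend on the initial value, and Kolmogorov's continuity theorem does not apply on $H$. Skorokhod's example shows that a flow need not exist \cite[Section 9.1.2]{DPZ}.

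Most known constructions remove the stochastic integral by a change of variables. This covers additive noise \cite{CF94,GLR11} and linear noise \cite{G13,G13s,G14}. The extension to locally monotone drifts by Gess, Liu and Schenke \cite{GLS20} treats additive L\'evy noise and retains (V). Linear fractional noise is treated in \cite{CG23}. For linear noise there are also Hilbert--Schmidt methods \cite{F95,MZZ08}. For nonlinear noise, flows and attractors of semilinear equations have been obtained by rough paths \cite{YLZ23,BS25} and regularity structures \cite{EW26,BG26}. These theories allow much rougher driving signals than ours, but need smooth coefficients: $C_b^5$ in \cite{EW26} and $C_b^3$ in \cite{BG26}.

We prove three results.
\begin{enumerate}[(1)]
\item Suppose that $A$ dissipates $\|u-v\|_E^2$, where the unit ball of $E$ has metric entropy $\mathbb H$ in $H$ and
\[
 \int_0^1\sqrt{\mathbb H(\delta)}\,d\delta<\infty .
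\]
Then \eqref{eq:spde} generates a compact random dynamical system (RDS) for \emph{every} Lipschitz $B$. In the dissipative case it has a finite-dimensional random attractor (Theorems \ref{thm:flow} and \ref{thm:attr}). The drift may be quasilinear and the noise infinite-dimensional. The coefficient $B$ need not be differentiable, bounded or small.
\item Under the hypotheses of \cite{G13} alone, the extension to Lipschitz noise is false. It fails just beyond the entropy condition, and it fails for the degenerate $p$-Laplacian even on an interval (Theorem \ref{thm:sharp}).
\item For affine noise, condition (V) is unnecessary, and the smallness condition of \cite{G13} in the case of quadratic coercivity can be relaxed to the optimal one (Theorem \ref{thm:affine}).
\end{enumerate}

For (1) we use no pathwise notion of solution. We follow finitely many It\^o solutions at once and show that the expected covering numbers of their positions satisfy a linear recursion. A maximum principle turns this into a bound that does not depend on the number of solutions. Chaining on dyadic time intervals then controls stochastic integrals uniformly over all initial data. The sum over the time scales is Dudley's integral \cite{D67}. Deriving covering estimates from a smoothing property is a familiar deterministic idea \cite{EMZ00,MP02}, and chaining has been used for finite-dimensional stochastic flows in \cite{CSS00}.

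Section 2 fixes the terminology and Section 3 contains the results. Examples follow in Section 4 and the main proofs in Section 5.

\section{Stochastic Flows and RDS}

Let $H,U$ be separable Hilbert spaces. Both norms are written $|\cdot|$, and $\B(r)$ is the closed ball of radius $r$ about $0$ in $H$. Let $W$ be a two-sided cylindrical Wiener process on $U$, realized on its canonical space $(\Omega,\F,\P)$, with ergodic shifts $\theta_t$ and augmented filtration $\F_t$.

A \emph{stochastic flow} is a family of maps $S(t,s;\omega):H\to H$, $s\le t$, with $S(s,s)=\mathrm{id}$ and $S(t,r)S(r,s)=S(t,s)$. We require $S(t,s;\omega)x$ to be measurable in $\omega$, continuous in $(t,x)$ and right-continuous in $s$. The flow is a \emph{cocycle}, and then defines an RDS, if $S(t+h,s+h;\omega)=S(t,s;\theta_h\omega)$ identically. It is \emph{compact} if almost surely all maps $S(t,s)$, $s<t$, send bounded sets to precompact sets.

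A family of sets $D(s)$ is \emph{tempered} if $e^{\eta s}\sup_{x\in D(s)}|x|\to0$ as $s\to-\infty$ for every $\eta>0$. A \emph{random attractor} is a family of nonempty compact sets $\A(t,\omega)$, with $\operatorname{dist}(x,\A(t,\cdot))$ measurable, such that almost surely
\[
 S(t,s)\A(s)=\A(t),\qquad
 \lim_{s\to-\infty}\sup_{x\in D(s)}\operatorname{dist}(S(t,s)x,\A(t))=0
\]
for all times and all tempered $D$. It is \emph{strictly stationary} if $\A(t,\omega)=\A(0,\theta_t\omega)$.

The next two lemmas are versions of standard facts, cf.\ \cite{KS97} and \cite{CDF97}.

\begin{lemma}\label{lem:perfect}
If, for each $h$, a stochastic flow satisfies the cocycle identity almost surely, then it is indistinguishable from a cocycle.
\end{lemma}
\begin{proof}
Put $S_h(t,s;\omega)=S(t-h,s-h;\theta_h\omega)$. Let $\Omega_0$ be the set of $\omega$ for which the flow $S_h(\omega)$ is the same for Lebesgue-almost all $h$. A flow is determined by countably many values, so by Fubini's theorem $\Omega_0$ is measurable and has full measure. It is shift invariant because $S_h(t,s;\theta_r\omega)=S_{h+r}(t+r,s+r;\omega)$. Take the common value $\int_0^1S_h(t,s;\omega)x\,dh$ on $\Omega_0$, and the identity elsewhere.
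\end{proof}

\begin{lemma}\label{lem:crit}
Let $S$ be a compact stochastic flow. Suppose that almost surely there are $\gamma>0$ and closed bounded sets $F(t)$ such that, for each $t$, $S(t,s)\B(e^{-\gamma s})\subseteq F(t)$ for all sufficiently negative $s$. Then $S$ has a random attractor. If $S$ is a cocycle, the attractor can be chosen strictly stationary. If in addition $\gamma$ is deterministic, then $\A(t)\subseteq F(t)$ almost surely.
\end{lemma}
\begin{proof}
Let $\Omega_\eta$ be the set on which, at every time $t$, a single compact set attracts all the families $D_k(s)=\B(ke^{-\eta s})$, $k\ge1$. On $\Omega_\eta$ the closure of
\[
 \bigcup_k\bigcap_{r<t}\overline{\bigcup_{s<r}S(t,s)D_k(s)}
\]
is compact and invariant, and attracts every $D_k$ \cite[Theorem 2.7]{G13}. Hence it attracts every tempered family. Both $\Omega_\eta$ and the distance to this set can be expressed through countably many times and points, so they are measurable. The compact sets $\overline{S(t,t-1)F(t-1)}$ show that $\omega\in\Omega_\eta$ whenever $\eta<\gamma(\omega)$. We use the largest admissible $\eta\in\{1,\frac12,\frac13,\dots\}$, and put $\A=\{0\}$ on the exceptional set.

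For a cocycle, a time shift only changes $k$ by a constant factor. Thus $\Omega_\eta$ is invariant, and by ergodicity it has full measure for all small deterministic $\eta$. Using such an $\eta$ gives the remaining assertions.
\end{proof}

\section{Setup and Main Results}

Let $V$ be a separable reflexive Banach space, continuously and densely embedded in $H$. Fix $c_V$ with $|v|^2\le c_V\|v\|_V^2$. For $A:V\to V^*$, $\alpha>1$, $c,C>0$ and $f\ge0$ we use the following conditions, for all $u,v,w\in V$.
\begin{enumerate}
\item[(A1)] $s\mapsto\la A(u+sv),w\ra$ is continuous.
\item[(A2)] $2\la A(u)-A(v),u-v\ra\le C|u-v|^2$.
\item[(A3)] $2\la A(v),v\ra\le C|v|^2-c\|v\|_V^\alpha+f$.
\item[(A4)] $\|A(v)\|_{V^*}^{\alpha/(\alpha-1)}\le C\|v\|_V^\alpha+f$.
\item[(A5)] The embedding $V\subseteq H$ is compact.
\end{enumerate}
In the proofs, $c$ and $C$ may change from line to line.

\subsection{Affine noise}
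We begin with the equation of \cite{G13},
\begin{equation}\label{eq:affine}
 dX_t=A(t,X_t)\,dt+d\widetilde W_t+\mu X_t\circ d\beta_t .
\end{equation}
Here $\widetilde W$ is a trace-class Wiener process in $H$ and $\beta$ is an independent real Brownian motion. In this subsection $A=A(t,v;\omega)$ is jointly measurable and $c,C$ may depend on $\omega$. The function $f=f(t,\omega)$ satisfies $\int_{-\infty}^te^{\eta r}f(r)\,dr<\infty$ for all $t$ and all $\eta>0$. As in \cite{G13}, the flow is defined through a random PDE, here \eqref{eq:rpde}. Its trajectories solve \eqref{eq:affine} when $A$ is progressively measurable.

\begin{theorem}\label{thm:affine}
Assume {\rm(A1)--(A5)}, with either $\alpha>2$, or $\alpha=2$ and $C<c/c_V$ in {\rm(A3)}. Then \eqref{eq:affine} generates a compact stochastic flow with a random attractor. If $A(t,v;\omega)=A(0,v;\theta_t\omega)$, the flow can be chosen to be a cocycle and the attractor strictly stationary.
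\end{theorem}

\begin{remark}
For $\alpha=2$, \cite[Theorem 3.6]{G13} requires $C<c/(4c_V)$. Our constant is optimal. Indeed, equality holds for $A=\Delta+\lambda_1$, with $\lambda_1$ the first Dirichlet eigenvalue, and without noise this equation has a line of equilibria.

Condition (V) of \cite{G13} asks for an operator $M$ satisfying (A1), (A4) and $\la M(u)-M(v),u-v\ra\le-c\|u-v\|_V^\alpha$. It fails if $V$ contains $\ell^q$ with $q>\alpha$. To see this, average $-\la M(v),v\ra$ over $v=\sum_{i\le n}\pm e_i$. Flipping one sign at a time gives the lower bound $cn$, while (A4) gives the upper bound $Cn^{\alpha/q}$.
\end{remark}

\subsection{Generation of stochastic flows}
From now on $A$ is deterministic and autonomous, and $f$ is constant. We replace (A4) by the weaker condition
\begin{enumerate}
\item[(A4$'$)] $\|A(v)\|_{V^*}^{\alpha/(\alpha-1)}\le C(1+\|v\|_V^\alpha)(1+|v|^k)$ for some $k\ge0$.
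\end{enumerate}
Writing $\|\cdot\|_2$ for the Hilbert--Schmidt norm, we assume
\begin{enumerate}
\item[(B)] $B:H\to L_2(U,H)$ satisfies $\|B(u)-B(v)\|_2\le\sigma|u-v|$ for some $\sigma>0$.
\end{enumerate}
Let $X^{s,x}$ be the solution of \eqref{eq:spde} started from $x$ at time $s$ (Appendix \ref{app}). For $K\subseteq H$, let $N(K,\delta)$ be the least number of sets of $H$-diameter at most $\delta$ that cover $K$. Our main hypothesis strengthens (A2).
\begin{enumerate}
\item[(E)] There is a Banach space $E$, with continuous embeddings $V\subseteq E\subseteq H$, such that
\[
 2\la A(u)-A(v),u-v\ra\le C|u-v|^2-\|u-v\|_E^2\qquad(u,v\in V),
\]
and $\mathbb H(\delta):=\log N(\{\|v\|_E\le1\},\delta)$ satisfies $\int_0^1\sqrt{\mathbb H(\delta)}\,d\delta<\infty$.
\end{enumerate}

\begin{theorem}\label{thm:flow}
Assume {\rm(A1), (A3), (A4$'$), (B)} and {\rm(E)}. There is a compact cocycle $S$, jointly continuous in $(t,s,x)$, such that $S(\cdot,s)x=X^{s,x}$ almost surely for each $(s,x)$. Moreover:
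\begin{enumerate}[\rm(i)]
\item Almost surely, $S(t,s)$ is H\"older continuous on bounded sets with every exponent less than $1$, locally uniformly in $s\le t$.
\item For all $p,T>0$ and $\varrho\ge1$,
\[
 \E\sup_{0\le s\le t\le T}\ \sup_{|x|\le\varrho}|S(t,s)x|^p\le C_{p,T}\,\varrho^p .
\]
\end{enumerate}
\end{theorem}

\subsection{Existence of a random attractor}
Away from the origin, It\^o's formula gives $d\log|X|=\ell(X)\,dt+\la q(X),dW\ra$, where
\[
 q(v)=\frac{B(v)^*v}{|v|^2},\qquad
 \ell(v)=\frac{2\la A(v),v\ra+\|B(v)\|_2^2}{2|v|^2}-|q(v)|^2 .
\]
Let $\ell_\infty$ be the upper limit of $\ell(v)$ as $|v|\to\infty$, $v\in V$. Our dissipativity condition is
\begin{enumerate}
\item[(D)] Either $\ell_\infty=-\infty$, or $\ell_\infty<0$ and $q(v)$ converges in $U$ as $|v|\to\infty$.
\end{enumerate}
This is automatic if $\alpha>2$. It also holds if $\alpha=2$, $C<c/c_V$ in (A3), and $\|B(v)\|_2=o(|v|)$. In the latter case it persists when an independent term $\mu X\circ d\beta$ is added.

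\begin{theorem}\label{thm:attr}
Under the hypotheses of Theorem \ref{thm:flow} and {\rm(D)}, the cocycle $S$ has a strictly stationary random attractor. There is a deterministic $d_*<\infty$ such that almost surely
\[
 \limsup_{\delta\to0}\frac{\log N(\A(0),\delta)}{\log(1/\delta)}\le d_* .
\]
\end{theorem}

\subsection{Sharpness}
Let $\Lambda$ be self-adjoint with compact inverse and eigenvalues $0<\lambda_0\le\lambda_1\le\cdots$. For $A=-\Lambda$ and $V=E=D(\Lambda^{1/2})$, the entropy integral is finite exactly when $\sum_{n\ge1}(n\lambda_n)^{-1/2}<\infty$ \cite[Section 2.5]{T14}. So Theorem \ref{thm:flow} applies if $\lambda_n\ge cn(\log n)^\gamma$ with $\gamma>2$.

\begin{theorem}\label{thm:sharp}
In each of the following cases there are a bounded $B$ satisfying {\rm(B)} and a time $T>0$ such that $x\mapsto X_T^{0,x}$ has no continuous modification.
\begin{enumerate}[\rm(i)]
\item $A=-\Lambda$, for any $\Lambda$ with $\sum_n\lambda_n^{-1}=\infty$.
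\item $A=-\Lambda$, for a suitable $\Lambda$ with $\lambda_n\asymp n(\log n)^2$.
\item $A(v)=\operatorname{div}(|\nabla v|^{\alpha-2}\nabla v)$ on $W_0^{1,\alpha}(\mathcal O)\subseteq L^2(\mathcal O)$, for any $\alpha>2$ and any bounded domain $\mathcal O\subseteq\R^d$, $d\ge1$.
\end{enumerate}
\end{theorem}

All these examples satisfy (A1)--(A5), (V) and (D). Case (i) is a simple variant of Skorokhod's example. Case (ii) shows that the range $\gamma>2$ is optimal, and that a Hilbert--Schmidt embedding $V\subseteq H$ is not enough. Case (iii) with $d=1$ shows that $\|u-v\|_E^2$ in (E) cannot be replaced by any higher power. We do not claim that the entropy condition is necessary for each individual $E$.

\section{Examples}

In this section $H$ is an $L^2$-space and $B$ is any coefficient satisfying (B). One may take the noise $\sum_k\sigma_k(\xi,X(\xi))\,d\beta_k$ with
\[
 \sum_k|\sigma_k(\xi,r)-\sigma_k(\xi,r')|^2\le\sigma^2|r-r'|^2,\qquad
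 \sum_k\|\sigma_k(\cdot,0)\|_{L^2}^2<\infty .
\]
On a torus or a smooth bounded domain of dimension $d$, the Sobolev space $H^s$ has $\mathbb H(\delta)\asymp\delta^{-d/s}$ \cite{BS67}. The entropy condition therefore reads $d<2s$.

\subsection{Stochastic $p$-Laplace equation}
Let $\alpha>2$, $\eta\in\R$, $V=W_0^{1,\alpha}(0,1)$ and
\[
 A(v)=(|v'|^{\alpha-2}v'+\nu v')'+\eta v .
\]
For every $\nu>0$, (E) holds with $E=H_0^1$ and a rescaled norm. Thus there are an RDS and a finite-dimensional random attractor for every $B$. For $\nu=0$ this is false, by Theorem \ref{thm:sharp}(iii).

\subsection{Allen--Cahn and Swift--Hohenberg equations}
Take $A(v)=v''+\eta v-v^3$ with $V=H_0^1(0,1)$, or $A(v)=-(1+\Delta)^2v+\eta v-v^3$ with $V=H^2(\mathbb T^d)$, $d\le3$. Since $V\subseteq L^\infty$, we have $\|v^3\|_{V^*}\le C\|v\|_V|v|^2$, which gives (A4$'$) with $\alpha=2$. Condition (E) holds with $E=V$ and a rescaled norm. Finally $\int v^4\ge c|v|^4$ gives $\ell_\infty=-\infty$. So Theorems \ref{thm:flow} and \ref{thm:attr} apply for every $B$.

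\subsection{Stochastic heat equations}
Let $A=-(-\Delta)^s$, with $\Delta$ the Dirichlet Laplacian of a smooth bounded domain, so that $\lambda_n\asymp n^{2s/d}$. By Theorems \ref{thm:flow} and \ref{thm:sharp}(i), a stochastic flow exists for all $B$ satisfying (B) if and only if $d<2s$. Our counterexamples are nonlocal. They leave open the case of pointwise Lipschitz coefficients $\sigma_k$ when $d\ge2s$.

\section{Proofs}

\subsection{Affine noise (Theorem \ref{thm:affine})}
Following \cite{G13}, we subtract the solution of an auxiliary nonlinear equation. We restart this solution at integer times, so that strong monotonicity is not needed.

Being separable, $V$ has an equivalent G\^ateaux differentiable norm $\|\cdot\|$ \cite[Chapter II]{DGZ}. The derivative $\mathcal J$ of $\|\cdot\|^\alpha/\alpha$ is monotone and hemicontinuous, with $\la\mathcal J(v),v\ra=\|v\|^\alpha$ and $\|\mathcal J(v)\|_{V^*}\le C\|v\|^{\alpha-1}$. Let $u^a$ solve
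\[
 du=-\mathcal J(u)\,dt+d\widetilde W+\mu u\circ d\beta\quad\text{on }[a,a+1],\qquad u_a=0 .
\]
The variables $\Upsilon_n=\sup_t|u_t^n|^2+\int_n^{n+1}\|u_t^n\|_V^\alpha\,dt$, $n\in\Z$, are identically distributed and integrable.

\emph{The flow.} Fix $\omega$ outside a null set. On $[n,n+1]$ put $X=u^n+e^{\mu\beta}Z$, where
\begin{equation}\label{eq:rpde}
 \dot Z=e^{-\mu\beta_t}\big(A(t,u_t^n+e^{\mu\beta_t}Z)+\mathcal J(u_t^n)\big).
\end{equation}
Our assumptions give $\kappa,c'>0$ with $2\la A(t,v),v\ra\le-4\kappa|v|^2-2c'\|v\|_V^\alpha+f+C$. By (A4) and Young's inequality,
\begin{equation}\label{eq:coerc}
 2\la A(t,v)+\mathcal J(u),v-u\ra\le-2\kappa|v-u|^2-c'\|v\|_V^\alpha+C(1+f+|u|^2+\|u\|_V^\alpha).
\end{equation}
Hence the right side of \eqref{eq:rpde} satisfies (A1)--(A4) with an integrable $f$, and \eqref{eq:rpde} is uniquely solvable from every initial time and value. Concatenation defines $S$, and (A2) gives
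\begin{equation}\label{eq:lip}
 |S(t,s)x-S(t,s)y|\le e^{C(t-s)+\mu(\beta_t-\beta_s)}|x-y| .
\end{equation}
Together with the flow property, this yields right-continuity in $s$. Measurability, and adaptedness if $A$ is progressively measurable, pass to the limit from the Galerkin approximations. In the adapted case the product rule shows that $X$ solves \eqref{eq:affine}.

On the overlap of their intervals, $e^{-\mu\beta}(u^a-u^{a'})$ almost surely has derivative $-e^{-\mu\beta}(\mathcal J(u^a)-\mathcal J(u^{a'}))$. So the grids $\Z$ and $h+\Z$ almost surely produce the same flow. For stationary $A$ this is the hypothesis of Lemma \ref{lem:perfect}.

\emph{Compactness.} We argue as in \cite{CCD99,G13s}. A bounded sequence of initial values gives solutions $Z$ that are bounded in $L^\alpha(V)$, with derivatives bounded in $L^{\alpha/(\alpha-1)}(V^*)$. By the Aubin--Lions lemma, a subsequence converges in $H$ at almost every time near the initial time. By \eqref{eq:lip} it converges at all later times.

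\emph{Absorption.} For $n\le s\le t\le n+1$, \eqref{eq:coerc} gives
\[
 |X_t-u_t^n|^2\le e^{-2\kappa(t-s)+2\mu(\beta_t-\beta_s)}|X_s-u_s^n|^2+R_n,
\]
where $R_n=C\exp(2|\mu|\operatorname{osc}_{[n,n+1]}\beta)\,(1+\Upsilon_n+\int_n^{n+1}f)$. Since $u_n^n=0$ and $|x+y|^2\le e^\kappa|x|^2+C|y|^2$,
\[
 |X_{n+1}|^2\le e^{-\kappa+2\mu(\beta_{n+1}-\beta_n)}|X_n|^2+CR_n .
\]
Almost surely $\beta_t=o(|t|)$, and $\sum_{n\le0}e^{\eta n}R_n<\infty$ for all $\eta>0$. Iterate the second inequality, and use the first on the two incomplete intervals. This verifies the hypothesis of Lemma \ref{lem:crit} with $\gamma=\kappa/4$. \qed

\subsection{Covering numbers}
In Sections 5.2--5.5 we assume the hypotheses of Theorem \ref{thm:flow}.

\begin{lemma}\label{lem:two}
There are $b,\tau_*>0$ with the following property. Let $Y=X-X'$ be the difference of two solutions on $[t,t+\tau]$, $\tau\le\tau_*$. Then there is a random variable $\Gamma\ge0$ such that
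\[
 |Y_{r'}|\le e^\Gamma|Y_r|\quad(t\le r\le r'\le t+\tau),\qquad
 \int_t^{t+\tau}\|Y_r\|_E^2\,dr\le e^\Gamma|Y_t|^2,
\]
and $\P(\Gamma>u\mid\F_t)\le e^{-4bu^2/\tau}$ for $u\ge\frac12$.
\end{lemma}
\begin{proof}
Put $\psi=2(B(X)-B(X'))^*Y/|Y|^2$, with $\psi=0$ where $Y=0$. Then $|\psi|\le2\sigma$. With $C$ from (E), let
\[
 \zeta_r=\int_t^r\la\psi,dW\ra-\frac12\int_t^r|\psi|^2+(C+\sigma^2)(r-t).
\]
It\^o's formula gives $d(e^{-\zeta}|Y|^2)\le-e^{-\zeta}\|Y\|_E^2\,dr$. So both inequalities hold with $\Gamma=\sup_{[t,t+\tau]}|\zeta|$. For small $\tau$ the drift part of $\zeta$ is at most $\frac14$ in modulus, and \eqref{eq:mart} bounds the probability by $2e^{-u^2/(32\sigma^2\tau)}$. Take $b=1/(256\sigma^2)$ and $\tau_*$ small.
\end{proof}

Consider a finite or countable family of solutions $X^i=X^{s_i,x_i}$, $i\in I$, with deterministic data. Fix $R>0$ and put $\delta_j=Re^{-j}$. For $a\le t$ define
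\begin{gather*}
 I(a,t)=\{i:\ s_i\le a,\ |X_r^i|\le R/2\text{ for all }r\in[a,t]\},\\
 K(a,t)=\{X_t^i:\ i\in I(a,t)\},\qquad N_j(a,t)=N(K(a,t),\delta_j).
\end{gather*}
Note that $N_0\le1$ and that $I(a,t)$ decreases in $t$. For finite $I$ we can choose, $\F_t$-measurably, sets $P_j\subseteq I(a,t)$ and maps $\pi_j:I(a,t)\to P_j$ with
\begin{equation}\label{eq:nets}
 \#P_j=N_j(a,t),\qquad |X_t^i-X_t^{\pi_ji}|\le\delta_j .
\end{equation}
For all large $k$, the solutions $X^i$ and $X^{\pi_ki}$ coincide at time $t$, hence afterwards. Starting from such an $i_k=\pi_ki$ and setting $i_{j-1}=\pi_{j-1}i_j$ defines a \emph{chain} of $i$.

Put $h(\lambda)=\log2+\mathbb H(e^{-6}\lambda^{-1/2})$. This function is nondecreasing, and (E) gives $\int_1^\infty\sqrt{h(\lambda)}\,\lambda^{-3/2}d\lambda<\infty$. In particular $h(\lambda)/\lambda\to0$.

\begin{lemma}\label{lem:rec}
There is $\lambda_*$ such that, for every finite family, all $R>0$, $a\le t$, $j\ge0$ and $\lambda\ge\lambda_*$,
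\[
 \E N_{j+1}(a,t+1/\lambda)\le e^{h(\lambda)}\E N_j(a,t)+\sum_{k\ge4}e^{-b\lambda k^2/32}\,\E N_{j+k}(a,t).
\]
\end{lemma}
\begin{proof}
Put $\tau=1/\lambda$, $J=j+4$ and $N_k=N_k(a,t)$, and condition on $\F_t$. Let $\Gamma(i,i')$ be the variable of Lemma \ref{lem:two} for $X^i-X^{i'}$. We shall mark some indices so that, at time $t+\tau$, every solution from $I(a,t)$ is within $6\delta_J$ of a marked one. Since $12\delta_J\le\delta_{j+1}$, the number of marks bounds $N_{j+1}(a,t+\tau)$.

\emph{Fine scales.} For $k\ge1$, mark $i\in P_{J+k}$ if $\Gamma(i,\pi_{J+k-1}i)>k/2$. The expected number of these marks is at most $\sum_{k\ge1}e^{-b\lambda k^2}N_{J+k}$. Follow a chain of any $i$ downwards until it meets a mark or reaches level $J$. At time $t+\tau$ the links traversed have total length at most
\[
 \sum_{k\ge1}e^{k/2}\delta_{J+k-1}\le5\delta_J .
\]
It remains to place a mark within $\delta_J$ of each element of $P_J$ at time $t+\tau$.

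\emph{Batches.} Let $m=\lceil e^{b\lambda}\rceil$. Split $P_J$ into at most $N_j+N_J/m$ batches, each with at most $m$ elements and with diameter at most $\delta_j$ at time $t$. Call a batch good if $\Gamma\le1$ for all its pairs. Mark all members of the other batches. Their expected number is at most $m^2e^{-4b\lambda}N_J\le4e^{-2b\lambda}N_J$.

In a good batch, mark a maximal subset $M$ whose mutual distances at time $t+\tau$ exceed $\delta_J$. By Lemma \ref{lem:two}, these distances exceed $e^{-5}\delta_j$ throughout $[t,t+\tau]$. For a fixed $i_0\in M$ the same lemma gives
\[
 \int_t^{t+\tau}\frac1{\#M}\sum_{i\in M}\|X_r^i-X_r^{i_0}\|_E^2\,dr\le e\delta_j^2 .
\]
So at some time at least half of the points of $M$ lie in an $E$-ball of radius $e\delta_j\sqrt\lambda$. This ball is covered by $\exp\mathbb H(e^{-6}\lambda^{-1/2})$ sets of diameter at most $e^{-5}\delta_j$, and each contains at most one of the points. Hence $\#M\le e^{h(\lambda)}$.

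Altogether, the expected number of marks is at most
\[
 e^{h(\lambda)}N_j+\big(e^{h(\lambda)-b\lambda}+4e^{-2b\lambda}\big)N_{j+4}+\sum_{k\ge5}e^{-b\lambda(k-4)^2}N_{j+k}.
\]
For large $\lambda$ the middle coefficient is at most $e^{-b\lambda/2}$. Also $(k-4)^2\ge k^2/32$ for $k\ge5$.
\end{proof}

We regularize $h$ by setting
\[
 g(\lambda)=\sqrt\lambda+\frac1\lambda\int_\lambda^{2\lambda}h(v)\,dv .
\]
Then $g$ is nondecreasing and locally Lipschitz, with $h(\lambda)\le g(\lambda)-\sqrt\lambda\le h(2\lambda)$ and $g'(\lambda)\le\lambda^{-1/2}+2h(2\lambda)/\lambda$. Therefore
\begin{equation}\label{eq:tail}
 \mathcal D(L):=\int_L^\infty\sqrt{g(\lambda)}\,\lambda^{-3/2}\,d\lambda\longrightarrow0\qquad(L\to\infty).
\end{equation}
Put $\eta=b/128$. Enlarge $\lambda_*\ge1/\tau_*$ so that for $\lambda\ge\lambda_*$
\begin{equation}\label{eq:g}
 h(\lambda)+2\le g(\lambda)\le\eta\lambda,\qquad g'(\lambda)\le\eta\ \text{ a.e.},\qquad\sum_{k\ge4}e^{-b\lambda k^2/64}\le1 .
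\end{equation}

\begin{proposition}\label{prop:entropy}
For every countable family, all $R>0$, $a\in\R$, $t>0$ and $j\ge0$ with $(j+1)/t\ge\lambda_*$,
\[
 \E N_j(a,a+t)\le\exp\big(j\,g((j+1)/t)\big).
\]
\end{proposition}
\begin{proof}
By K\"onig's lemma, the covering number of a countable set is the supremum of those of its finite subsets. So we may take $I$ finite. Let $\Theta$ be the supremum, over all admissible $(j,t)$, of the left side divided by the right side. Then $\Theta\le\#I<\infty$. For $j=0$ the ratio is at most $1$.

For $j\ge1$ put $\lambda=(j+1)/t$, and apply Lemma \ref{lem:rec} between the times $a+j/\lambda$ and $a+t$. The pairs $(j-1+k,\,j/\lambda)$, $k\ge0$, are admissible. By \eqref{eq:g}, their exponents satisfy
\begin{align*}
 (j-1+k)\,g\big(\lambda(1+k/j)\big)&\le(j-1+k)\big(g(\lambda)+\eta\lambda k/j\big)\\
 &\le(j-1)g(\lambda)+2\eta\lambda k^2 .
\end{align*}
Consequently
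\[
 \E N_j(a,a+t)\le\Theta e^{(j-1)g(\lambda)}\big(e^{h(\lambda)}+1\big)\le\tfrac12\Theta e^{jg(\lambda)} .
\]
Thus $\Theta\le\max(1,\Theta/2)$, which forces $\Theta\le1$.
\end{proof}

\subsection{A uniform bound for stochastic integrals}

\begin{proposition}\label{prop:int}
For every $T\ge1$ there are $C_T$ and a sequence $\varepsilon_L\to0$ with the following property. Take any countable family of solutions, any time interval of length $T$, any $R>0$ and any integer $L\ge1$. Let $G:H\times H\to U$ be bounded by $1$ and $(e^L/R)$-Lipschitz in each variable. Then, outside an event of probability at most $C_Te^{-L^{3/2}}$,
\[
 \Big|\int_s^t\la G(X_r^i,X_r^{i'}),dW_r\ra\Big|\le\varepsilon_LL
\]
simultaneously for all $i,i'$ and all subintervals $[s,t]$ on which both solutions are defined and stay in $\B(R/2)$.
\end{proposition}
\begin{proof}
The event on which the bound fails increases with the family, so let $I$ be finite. Fix an integer $m_0\ge0$ with $2^{m_0}\ge\lambda_*$, and put $J=4L$.

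\emph{One dyadic interval.} Let $[t,t+\tau]$ be dyadic, with $\tau=2^{-m}$ and $m\ge m_0$. Use the nets \eqref{eq:nets} for $I(t-\tau,t)$. Put
\[
 n_j=j\,g((j+1)/\tau),\qquad d_j=2e^{1-j/4},\qquad
 M_r^{i,i'}=\int_t^r\la G(X^i,X^{i'}),dW\ra .
\]
By \eqref{eq:g}, $j^{3/2}2^{m/2}\le n_j\le bj^2/(64\tau)$. We require the following. Suprema and brackets refer to $[t,t+\tau]$.
\begin{enumerate}[(a)]
\item $\#P_j\le e^{2n_j}$ for all $j\ge J$.
\item $\Gamma(i,\pi_{j-1}i)\le j/2$ for all $j>J$ and $i\in P_j$.
\item $\sup|M^{i,i'}|\le\sqrt{10\tau n_J}$ for all $i,i'\in P_J$.
\item For all $j>J$ and $i,i'\in P_j$, the martingale $D=M^{i,i'}-M^{\pi_{j-1}i,\pi_{j-1}i'}$ satisfies $\sup|D|\le d_j\sqrt{10\tau n_j}$ if $\la D\ra\le\tau d_j^2$.
\end{enumerate}
By Proposition \ref{prop:entropy} and Markov's inequality, (a) fails at level $j$ with probability at most $e^{-n_j}$. The event (a) belongs to $\F_t$. On it, (b) fails at level $j$ with conditional probability at most $e^{2n_j-bj^2/\tau}\le e^{-n_j}$. For (c) and (d), \eqref{eq:mart} gives the bound $2e^{4n_j-5n_j}$. So (a)--(d) hold outside an event of probability at most $4\sum_{j\ge J}e^{-n_j}$.

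By (b), the two ends of a link at level $j$ stay within distance $Re^{1-j/2}$. The integrand of $D$ is therefore at most $2e^{L+1-j/2}\le d_j$, and the proviso in (d) is met. Telescoping along chains of $i$ and $i'$, we find for all $i,i'\in I(t-\tau,t)$
\begin{equation}\label{eq:chi}
 \sup|M^{i,i'}|\le\chi_m:=\sqrt{10\tau n_J}+\sum_{j>J}d_j\sqrt{10\tau n_j}.
\end{equation}

\emph{Summation.} The probability that \eqref{eq:chi} fails on some dyadic interval meeting the given time interval is at most
\[
 \sum_{m\ge m_0}4(2^mT+2)\sum_{j\ge4L}\exp(-j^{3/2}2^{m/2})\le C_Te^{-L^{3/2}} .
\]
With $\lambda=(j+1)2^m$, monotonicity of $g$ gives
\[
 \sqrt{\tau n_j}\le(j+1)\sqrt{g(\lambda)/\lambda}\le2(j+1)\int_\lambda^{2\lambda}\sqrt{g(v)}\,v^{-3/2}\,dv .
\]
For fixed $j$ these ranges of integration do not overlap. As $\sum_j(j+1)d_j<\infty$, we obtain $\sum_m\chi_m\le CL\,\mathcal D(L)$.

Now let $i,i'$ and $[s,t]$ be as in the statement. Let $t_m$ be the first point of $2^{-m}\Z$ not below $s+2^{-m}$. Then $t_m\downarrow s$, and $[t_m,t_{m-1}]$ consists of at most two dyadic intervals of length $2^{-m}$. To the right of $t_{m_0}$ use at most $2^{m_0}T$ intervals of length $2^{-m_0}$. If one of these intervals has length $2^{-m}$ and left endpoint $t'\le t$, then $t'-2^{-m}\ge s$. So $i,i'\in I(t'-2^{-m},t')$, and \eqref{eq:chi} applies. The integral is thus at most $(2+2^{m_0}T)\sum_m\chi_m$, and \eqref{eq:tail} finishes the proof.
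\end{proof}

\subsection{Generation of stochastic flows (Theorem \ref{thm:flow})}
Let $V_0\subseteq V$ be countable and dense in $H$. We work with the family $X^{s,x}$, $(s,x)\in\Q\times V_0$. All times lie in $[-T,T]$, for an arbitrary integer $T$.

\emph{Step 1: growth.} Let $\varrho\ge1$ and $R=2\varrho e^L$. The map $u\mapsto B(u)^*u/(\varrho^2+|u|^2)$ is bounded by $C$ and is $(C/\varrho)$-Lipschitz. So a fixed multiple $G$ of it is admissible in Proposition \ref{prop:int}. By (A3),
\[
 d\log(\varrho^2+|X|^2)\le C\,dt+C\la G(X),dW\ra .
\]
Outside the exceptional event, a solution started in $\B(\varrho)$ therefore satisfies $|X_t|^2\le2\varrho^2e^{CT+C\varepsilon_LL}$ until it leaves $\B(\varrho e^L)$. For large $L$, independently of $\varrho$, it cannot leave. Hence
\begin{equation}\label{eq:growth}
 \P\Big(\sup_{s\le t}\sup_{|x|\le\varrho}|X_t^{s,x}|>\varrho e^L\Big)\le C_Te^{-L^{3/2}}\qquad(L\ge1).
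\end{equation}

\emph{Step 2: dependence on the initial value.} Fix an integer $R$ and put $\delta=Re^{-L}$. The map
\[
 (u,v)\longmapsto\frac{(B(u)-B(v))^*(u-v)}{\delta^2+|u-v|^2}
\]
is bounded by $\sigma$. It is $(\sigma/\delta)$-Lipschitz in each variable, because $y/(\delta^2+|y|^2)$ is bounded by $1/(2\delta)$ and its derivative by $1/(\delta^2+|y|^2)$. Apply It\^o's formula to $\log(\delta^2+|Y|^2)$, where $Y=X^i-X^{i'}$. By Proposition \ref{prop:int} and the Borel--Cantelli lemma, almost surely for all large $L$,
\[
 |Y_t|^2\le\big(|Y_r|^2+R^2e^{-2L}\big)e^{CT+C\varepsilon_LL}
\]
whenever both solutions stay in $\B(R/2)$ on $[r,t]$. For small $|Y_r|$ choose $L=\lfloor\log(R/|Y_r|)\rfloor$, and otherwise use $|Y_t|\le R$. In view of \eqref{eq:growth}, almost surely for every $\vartheta\in(0,1)$ and every $\varrho$,
\begin{equation}\label{eq:holder}
 |X_t^i-X_t^{i'}|\le C(\omega,T,\varrho,\vartheta)\,|X_r^i-X_r^{i'}|^\vartheta
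\end{equation}
for all $i,i'$ with $x_i,x_{i'}\in\B(\varrho)$ and all $s_i\vee s_{i'}\le r\le t$.

\emph{Step 3: dependence on the initial time.} Fix $x\in V_0$ and $\delta\in(0,1)$. By (A3), (A4$'$) and Young's inequality, $2\la A(v),v-x\ra+\|B(v)\|_2^2\le C_x$ when $|v-x|\le1$. It\^o's formula and \eqref{eq:mart} give, for large $n$ and all $s$,
\[
 \P\Big(\sup_{s\le t\le s+2/n}|X_t^{s,x}-x|>\delta\Big)\le2e^{-c(x,\delta)n}.
\]
So almost surely, for large $n$, none of these events occurs with $s\in n^{-1}\Z\cap[-T,T]$. For any rational $s$, compare $X^{s,x}$ with $X^{\lfloor ns\rfloor/n,x}$ from time $s$ on, using \eqref{eq:holder}. As $\delta$ is arbitrary,
\[
 \sup_{s\in\Q}\ \sup_{s\le t\le s+1/n}|X_t^{s,x}-x|\longrightarrow0\quad\text{almost surely}.
\]
Another application of \eqref{eq:holder} shows that $s\mapsto X^{s,x}_{\cdot\vee s}\in C([-T,T];H)$ is uniformly continuous on the rationals.

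\emph{Step 4: conclusion.} By Steps 2 and 3, $(t,s,x)\mapsto X_t^{s,x}$ almost surely has a continuous extension $S(t,s)x$ to all $s\le t$ and $x\in H$. On the exceptional set take the identity. Approximating initial times from below in \eqref{eq:holder}, we get on bounded sets
\[
 |S(t,s)x-S(t,r)y|\le C|S(r,s)x-y|^\vartheta\qquad(s\le r\le t).
\]
This proves the flow property and (i). Assertion (ii) follows from \eqref{eq:growth}. Adjoining any given $(s,x)$ to the countable family and using \eqref{eq:holder} shows that $S(\cdot,s)x=X^{s,x}$ almost surely. In particular, the flows over non-overlapping time intervals are independent.

By Proposition \ref{prop:entropy}, almost surely $K(a,a')$ is precompact for all rational $a<a'$ and all integers $R$. If $D$ is bounded and $s<a<a'<t$, then $S(a',s)D\subseteq\overline{K(a,a')}$ for large $R$. So $S(t,s)D$ is precompact. Finally, uniqueness of solutions gives the cocycle identity almost surely for each $h$, and Lemma \ref{lem:perfect} applies. \qed

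\subsection{Existence of random attractors (Theorem \ref{thm:attr})}

\emph{Step 1: large balls shrink.} Let $\Phi(\varrho)=\sup_{|x|\le\varrho}|S(1,0)x|$. We claim that for some $p>0$ and $\nu\in(0,1)$,
\begin{equation}\label{eq:lyap}
 \E\,\Phi(\varrho)^p\le\nu\varrho^p+C\qquad(\varrho\ge0).
\end{equation}
Fix an integer $k\ge1$, and put $\epsilon=\varrho e^{-k}$ and $R=2\varrho e^k$. If $\ell_\infty=-\infty$, let $\mu=0$ and $\delta=1+\sup_{|v|\ge1}|q(v)|$. Otherwise let $\mu=\lim q(v)\in U$ and $\delta=e^{-k}$. Take a smooth $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For large $\varrho$, the map
\[
 G(v)=\delta^{-1}\chi(|v|/\epsilon)\,(q(v)-\mu)
\]
is bounded by $1$ and is $C/(\delta\epsilon)$-Lipschitz. So Proposition \ref{prop:int} applies with $L=3k+C$.

Consider a solution from the countable family, started in $\B(\varrho)$ at time $0$, with $|X_1|>\epsilon$. Integrate $d\log|X|$ from the last time at which $|X|\le\epsilon$, or from $0$ if there is none. On that interval $q(X)=\mu+\delta G(X)$. Moreover $\ell(X)\le\ell_\epsilon:=\sup_{|v|\ge\epsilon}\ell(v)$, which is negative for large $\varrho$. Using \eqref{eq:growth} and locality of the stochastic integral, we obtain with probability at least $1-Ce^{-k^{3/2}}$
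\[
 \log\frac{\Phi(\varrho)}\varrho\le\max\Big\{-k+\sup_{0\le s\le1}\la\mu,W_1-W_s\ra,\ \ell_\epsilon+\la\mu,W_1\ra\Big\}+\delta\varepsilon_LL .
\]
Let $\varrho\to\infty$ and then $k\to\infty$. The last term is $o(k)$ if $\ell_\infty=-\infty$, and $o(1)$ otherwise. In both cases
\[
 \big(\Phi(\varrho)/\varrho-e^{\ell_\infty+\la\mu,W_1\ra}\big)^+\longrightarrow0\quad\text{in probability}.
\]
By Theorem \ref{thm:flow}(ii), all powers of $\Phi(\varrho)/\varrho$ are uniformly integrable. Hence $\limsup\E(\Phi(\varrho)/\varrho)^p\le\exp(p\ell_\infty+p^2|\mu|^2/2)$, which is less than $1$ for small $p$. This proves \eqref{eq:lyap}.

\emph{Step 2: absorption.} Iterate \eqref{eq:lyap} by independence, and use Theorem \ref{thm:flow}(ii) on the first and last intervals. For integers $n>m$,
\[
 \E\sup_{s\in[-n-1,-n]}\ \sup_{t\in[-m-1,-m]}\ \sup_{|x|\le\varrho}|S(t,s)x|^p\le C(\nu^{n-m}\varrho^p+1).
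\]
Choose $\gamma>0$ with $\nu e^{10p\gamma}\le1$, and take $\varrho=e^{\gamma(n+1)}$. For $2m\le n\le10m$, the supremum of $|S(t,s)x|$ exceeds $e^{\gamma m}$ with probability at most $Ce^{-p\gamma m}$. By the Borel--Cantelli lemma there is $t_0(\omega)<0$ such that
\begin{equation}\label{eq:abs}
 S(t,s)\B(e^{-\gamma s})\subseteq\B(e^{-\gamma t})
\end{equation}
for $t\le t_0$ and $9t\le s\le3t$. Every number at least $3$ is a product of numbers in $[3,9]$, so \eqref{eq:abs} holds for all $s\le3t$. Absorption at times $t>t_0$ follows by applying $S(t,t_0)$. Lemma \ref{lem:crit} gives a strictly stationary attractor with $\A(t)\subseteq\B(e^{-\gamma t})$ for $t\le t_0$.

\emph{Step 3: dimension.} Let $\lambda=\max(\lambda_*,2\gamma)$, $t_j=(j+1)/\lambda$ and $R_j=4e^{\gamma t_j}$. For large $j$, invariance shows that each point of $\A(0)$ ends a trajectory that stays in $\B(R_j/4)$ on $[-t_j,0]$. By continuity of $S$, $\A(0)$ lies in the closure of $K(-t_j,0)$, formed with $R=R_j$. Proposition \ref{prop:entropy} and the Borel--Cantelli lemma give $N(\A(0),R_je^{-j})\le e^{2jg(\lambda)}$ for all large $j$. Since $R_je^{-j}\le4e^{(1-j)/2}$, we may take $d_*=4g(\lambda)$. \qed

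\subsection{Counterexamples (Theorem \ref{thm:sharp})}
Let $\Pi_r$ denote the radial projection onto the ball of radius $r$. It is $1$-Lipschitz.

\emph{Case (i).} Let $e_n$ be the eigenvectors. Take $U=H$ and
\[
 B(v)w=\big\la\Pi_1(v-\la v,e_0\ra e_0),w\big\ra e_0 .
\]
For $x=\sum_{n\ge1}x_ne_n\in\B(1)$ we have $\la X_T^{0,x},e_0\ra=\sum_nx_nG_n$, where
\[
 G_n=\int_0^Te^{-\lambda_0(T-t)-\lambda_nt}\la e_n,dW_t\ra .
\]
These are independent Gaussian variables with variances at least $c/\lambda_n$. So $\sum_nG_n^2=\infty$ almost surely. Hence $X_T^{0,x}$ is unbounded on the finitely supported rational vectors in every neighbourhood of $0$.

\medskip
\emph{A common construction for (ii) and (iii).} One part of the initial value selects, on each time scale, the Brownian motion that multiplies the other part. For almost every $\omega$, some selection amplifies arbitrarily small data to a fixed size.

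Put $\tau_0=1$. For $m\ge1$ use the parameters
\[
 \begin{array}{llll}
 \text{(ii):}&\tau_m=m^{-2}4^{-m},&d_m=4^m,&r_m=1/m,\\
 \text{(iii):}&\tau_m=4^{-m},&d_m=16^m,&r_m=\delta^m,
 \end{array}
\]
with a small $\delta>0$ chosen below. In both cases $4\le\tau_{m-1}/\tau_m\le16$ and
\begin{equation}\label{eq:gain}
 \sum_{1\le k<m}\sqrt{d_k\tau_k}\ge\log(1/r_{m+1})-C .
\end{equation}
Let $U=\bigoplus_m\R^{d_m}$ and $W=(W^m)$. Let $\phi_m$ be $1$ on $[\tau_m,2\tau_m]$, zero outside $(2\tau_{m+1},\tau_{m-1})$, and linear in between. It is $(2/\tau_m)$-Lipschitz, and $\sum_m\phi_m=1$ on $(0,\frac12]$.

Write $\mathsf T_t$ for the semigroup of $\dot z=A(z)$. The operator $A$ is homogeneous of degree $\alpha-1$, with $\alpha=2$ in (ii). We shall find an orthogonal projection $P$, a vector $\varphi$ and a bounded Lipschitz map $\Psi:H\to U$ with the following properties, for $r,t\in[0,1]$.
\begin{enumerate}
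\item[(P1)] $\mathsf T_r\varphi\in PH$ and $0<c\le|\mathsf T_r\varphi|\le1$.
\item[(P2)] For every finite sequence $\xi=(\xi_m)_{m\le M}$ of unit vectors $\xi_m\in\R^{d_m}$ there is a solution $z_t^\xi\in\ker P$ of $\dot z=A(z)$. All the points $z_t^\xi$ lie in one compact set.
\item[(P3)] For $v=y\mathsf T_r\varphi$, $y\ge0$, we have $A(v+z_t^\xi)=A(v)+A(z_t^\xi)$ and $\Psi(v+z_t^\xi)=(r_m\phi_m(t)\xi_m)_{m\le M}$.
\end{enumerate}
Granting this, define (with $0/0=0$)
\[
 B(v)w=\frac{2\la\Psi(v),w\ra}{\max(|Pv|,|\Psi(v)|)}\,Pv .
\]
The map $(x,y)\mapsto x\otimes y/\max(|x|,|y|)$ is Lipschitz and has norm $\min(|x|,|y|)$. So $B$ is bounded and satisfies (B).

On $(0,\frac12]$ put $\rho=(\sum_mr_m^2\phi_m^2)^{1/2}\le1$ and $w_m=r_m\phi_m/\rho$. For $s=\tau_M$, the process $\beta_t^\xi=\sum_{m\le M}\int_s^tw_m\la\xi_m,dW^m\ra$ is a Brownian motion on $[s,\frac12]$. The solution started from $z_s^\xi$ at time $s$ is $z^\xi$. By It\^o's formula and uniqueness, the solution started from $y\varphi+z_s^\xi$, $y>0$, is
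\begin{equation}\label{eq:explicit}
 X_t=y_t\,\mathsf T_{\int_s^ty_r^{\alpha-2}dr}\,\varphi+z_t^\xi,\qquad y_t=ye^{2\beta_t^\xi-2(t-s)},
\end{equation}
as long as $y_t\le\rho(t)$ and $t\le\frac12$.

We now choose $\xi$ depending on $\omega$. Put
\[
 v_m(t)=\int_0^tw_m^2,\qquad v_m=v_m(\tfrac12),\qquad G_m=\int_0^{1/2}w_m\,dW^m,\qquad\xi_m^*=\frac{G_m}{|G_m|}.
\]
Since $\tau_m\le v_m\le\tau_{m-1}$, Chebyshev's inequality and the Borel--Cantelli lemma give $|G_m|\ge\frac12\sqrt{d_m\tau_m}$ for all large $m$. The process
\[
 b_m(t)=\int_0^tw_m\,dW^m-\frac{v_m(t)}{v_m}G_m
\]
is a time-changed Brownian bridge, independent of $G_m$. Hence $\E\sup_t|\la\xi_m^*,b_m(t)\ra|\le C\sqrt{v_m}$, and $Z=\sum_m\sup_t|\la\xi_m^*,b_m(t)\ra|$ is almost surely finite. For $t\in[\tau_{m+1},\tau_m]$ we have $v_k(t)=0$ for $k<m$, so
\[
 \Xi(t):=\sum_k\Big\la\xi_k^*,\int_t^{1/2}w_k\,dW^k\Big\ra\ge\sum_{k<m}|G_k|-Z .
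\]
On the same interval $\rho\ge r_{m+1}/2$. By \eqref{eq:gain} there is $\epsilon(\omega)>0$ such that
\[
 y_t^*:=\epsilon\,e^{-2\Xi(t)-2t}\le\rho(t)/2\qquad(0<t\le\tfrac12).
\]

Let $K_0$ consist of the points $y\varphi+z_{\tau_M}^\xi$ with $M\ge1$, $y\in\Q\cap[0,1]$, and $\xi$ in a fixed countable dense set. This set is countable and precompact. Formula \eqref{eq:explicit} holds simultaneously for these countably many deterministic data. For given $\omega$ and $M$, take such a pair $(y,\xi)$ close enough to $(y_{\tau_M}^*,(\xi_m^*)_{m\le M})$. Then $y_t^*/2\le y_t\le\rho(t)$ on $[\tau_M,\frac12]$, and in particular $y\le r_M$. Define
\[
 \Delta_M(s)=\sup\big\{|X_{s+1/4}^{s,x}-X_{s+1/4}^{s,x'}|:\ x,x'\in K_0,\ |x-x'|\le r_M\big\}.
\]
We have shown that almost surely $\Delta_M(\tau_M)\ge\frac c2\min_{[1/4,1/2]}y^*>0$ for all $M$. A continuous modification of $x\mapsto X_{1/4}^{0,x}$ would give $\Delta_M(0)\to0$ almost surely. This is impossible, since $\Delta_M(0)$ and $\Delta_M(\tau_M)$ have the same law. It remains to arrange (P1)--(P3).

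\medskip
\emph{Case (ii).} Let $H=\R\varphi\oplus U$ with $|\varphi|=1$, and let $P$ project onto $\R\varphi$. Put $\Lambda\varphi=\varphi$ and $\Lambda=1/\tau_m$ on $\R^{d_m}$. Then $\lambda_n\asymp n(\log n)^2$. Writing $x_m$ for the component of $x$ in $\R^{d_m}$, set
\[
 z_t^\xi=(r_me^{-t/\tau_m}\xi_m)_{m\le M},\qquad
 \Psi_m(x)=r_m\,\phi_m\Big(\tau_m\log\frac{r_m}{|x_m|}\Big)\frac{x_m}{|x_m|}.
\]
The map $\Psi_m$ vanishes unless $e^{-16}<|x_m|/r_m<1$. So it is Lipschitz in $x_m$, uniformly in $m$. Since $\sum r_m^2<\infty$, the map $\Psi$ is bounded and the set $\{x\in U:|x_m|\le r_m\text{ for all }m\}$ is compact. Properties (P1)--(P3) follow.

\medskip
\emph{Case (iii).} We use disjointly supported solutions, as in the entropy bounds of \cite{EZ08,G13}. Let $\mathcal U_a(t)$ be the Barenblatt solution of mass $a$ at time $1+t$, with $\mathcal U_{-a}=-\mathcal U_a$. Put $\kappa=(\alpha-2+\alpha/d)^{-1}$. Its explicit formula (see \cite[Section 4.1]{G13}) shows the following for $|a|\le1$ and $t\in[0,1]$. The support has radius at most $C|a|^{(\alpha-2)\kappa/d}$, and
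\[
 \|\mathcal U_a(t)\|_{L^2}^2=C|a|^{2-(\alpha-2)\kappa}(1+t)^{-\kappa}\le C|a| .
\]
Choose disjoint cubes in $\mathcal O$: two cubes $Q,Q'$, and cubes $Q_{m,i}$, $i\le d_m$, of side $c\,32^{-m}\le1$. Let $P$ be multiplication by $1_Q$. Let $\varphi$ be a Barenblatt profile centred in $Q$, with mass so small that (P1) holds.

Let $z^\xi$ be the sum of a fixed small nonzero Barenblatt solution in $Q'$ and of Barenblatt solutions with masses $r_m\xi_{m,i}$ centred in $Q_{m,i}$, $m\le M$. For small $\delta$, all supports stay inside their cubes up to time $1$. So $z^\xi$ is a solution and $A$ is additive as required. For small $\delta$ we also have $\sum d_mr_m<\infty$. Each block ranges over a compact set and the tails are uniformly small, which gives (P2).

The norm $\|z_t^\xi\|_{L^2(Q')}$ is a fixed positive multiple of $(1+t)^{-\kappa/2}$. Hence there is a Lipschitz function $\vartheta(v)$ of $\|v\|_{L^2(Q')}$ with $\vartheta(z_t^\xi)=t$ on $[0,1]$. Set
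\[
 \Psi_m(v)=\phi_m(\vartheta(v))\;\Pi_{r_m}\Big(\int_{Q_{m,i}}v\Big)_{i\le d_m}.
\]
The cubes are disjoint and $\sum(r_m/\tau_m)^2<\infty$, so $\Psi$ is bounded and Lipschitz. Conservation of mass gives (P3). \qed

\appendix
\section{Variational solutions}\label{app}

We use the following results from \cite[Theorems 4.2.4, 4.2.5]{PR07} and \cite[Theorem 1.1]{LR10}. Under (A1)--(A3), (A4$'$) and (B), equation \eqref{eq:spde} has, for each $(s,x)$, a unique adapted solution with continuous paths in $H$ and
\[
 \E\Big(\sup_{s\le t\le T}|X_t|^2+\int_s^T\|X_t\|_V^\alpha\,dt\Big)<\infty\qquad(T>s).
\]
It\^o's formula holds for $|X-v|^2$, $v\in V$, and for the squared distance of two solutions. In particular, uniqueness holds up to any stopping time. Under (A1)--(A4), the same is true for time-dependent $A$ with integrable $f$. This includes the deterministic case $B=0$.

We also use the exponential inequality for a continuous local martingale $M$ with $M_t=0$:
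\begin{equation}\label{eq:mart}
 \P\Big(\sup_{[t,t']}|M|>x,\ \la M\ra_{t'}\le v\ \Big|\ \F_t\Big)\le2e^{-x^2/(2v)} .
\end{equation}

\end{document}
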